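\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{assumption}[lemma]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{On the Vakhitov--Kolokolov criterion and spectral stability\\
of solitary waves for the nonlinear Dirac equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study solitary waves $\phi_\omega(x)e^{-i\omega t}$ of the Soler model
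\[
i\p_t\psi=-i\bm\alpha\cdot\bm\nabla\psi+m\beta\psi-f(\psi^*\beta\psi)\beta\psi,
\qquad \psi(x,t)\in\C^N,\quad x\in\R^n,
\]
with no restriction on their amplitude. In every dimension, for nondecreasing $f$, we prove that the linearization at a radial solitary wave has a positive eigenvalue whenever the charge satisfies $Q'(\omega)>0$. For $n=1$ and $f(s)=|s|^k$, $k>0$, we prove the converse: a positive eigenvalue exists if and only if $k>2$ and $\omega$ exceeds a threshold $\omega_k$. For the massive Gross--Neveu model ($n=k=1$) we also exclude nonreal unstable eigenvalues, so that the solitary waves are spectrally stable for all $\omega\in(0,m)$. The proofs use a self-adjoint Birman--Schwinger operator and a reduction to two Schr\"odinger equations with a monotone potential.
\end{abstract}

\section{Introduction}

The Soler model \cite{Soler} describes a spinor field that interacts with itself through the scalar $\psi^*\beta\psi$. Its cubic one-dimensional version is the massive Gross--Neveu model \cite{GN}. The energy has infinite Morse index at every solitary wave, so the variational theory of \cite{GSS} does not apply. The study of stability therefore begins with the operator $A_\omega$ obtained by linearizing at the wave, and with the following question.

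\begin{verse}
\it Can the unstable spectrum of $A_\omega$ be read off from the charge $Q(\omega)=\|\phi_\omega\|_{L^2}^2$?
\end{verse}

\begin{definition}
A solitary wave is \emph{linearly unstable} if $A_\omega$ has spectrum off the imaginary axis, and \emph{spectrally stable} if it has none.
\end{definition}

For ground states of the nonlinear Schr\"odinger equation the answer is the Vakhitov--Kolokolov criterion \cite{VK}: a positive eigenvalue is present exactly when $Q'(\omega)>0$. For the Dirac equation, Comech, Guan and Gustafson \cite{CGG} proved that the waves with $f(s)=s^k$ and $\omega$ close to $m$ have a positive eigenvalue if $n\le3$, $k\in\mathbb N$, $k>2/n$ (and $k<2$ if $n=3$). Boussa\"\i d and Comech \cite{BC17,BC19} removed the restrictions $k\in\mathbb N$ and $n\le 3$. They also proved spectral stability, again for $\omega$ close to $m$, when $k$ is at or slightly below $2/n$; for $n=1$ their range is $1<k\le2$.

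Less is known away from the nonrelativistic limit. Eigenvalues collide at the origin when $Q'$ vanishes \cite{BCS}. For $n=1$, Aldunate, Ricaud, Stockmeyer and Van Den Bosch \cite{ARSV} excluded positive eigenvalues in a part of the region $Q'\le0$, which for $k=1$ is $\omega>0.297\,m$; this part was enlarged for $k>1$ in \cite{ARS}. Spectral stability in the Gross--Neveu model is supported by the computations of \cite{BeC,Lakoba} and is recorded as a conjecture in \cite{ARSV}. It appears to have been open even for $\omega$ close to $m$.

In this paper we prove that $Q'(\omega)>0$ produces a positive eigenvalue at any amplitude and in any dimension, that this condition is also necessary for all powers in one dimension, and that the Gross--Neveu conjecture is true. Three of our tools have precedents. Continuation of a family of operators in the growth rate was used for other equations by Lin \cite{Lin}. Removing the symmetry modes by a differential substitution is familiar for the nonlinear Schr\"odinger equation \cite{CGNT,Martel}. The monotone quantity of Section~\ref{s-rad} is an indefinite matrix version of Sonin's function \cite[\S7.31]{Szego}.

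Section~\ref{s-results} contains the statements, and Section~\ref{s-waves} collects the facts on solitary waves that we need. Theorem~\ref{t1} is proved in Section~\ref{s-inst}. Theorem~\ref{t2} follows from it, Lemma~\ref{l-charge} (sign of $Q'$) and Proposition~\ref{p-real} (absence of positive eigenvalues). Theorem~\ref{t3} is proved in Section~\ref{s-gn}.

\section{Main results}\label{s-results}

Let $m>0$, let $f\in C(\R)$ be real-valued with $f(0)=0$, and consider
\begin{equation}\label{nld}
i\p_t\psi=D_m\psi-f(\psi^*\beta\psi)\beta\psi,
\qquad D_m=-i\bm\alpha\cdot\bm\nabla+m\beta,\qquad \psi(x,t)\in\C^N,\quad x\in\R^n.
\end{equation}
The Hermitian matrices $\alpha_j,\beta$ satisfy $D_m^2=-\Delta+m^2$, and $\beta=\operatorname{diag}(I_{N/2},-I_{N/2})$. For $n=1$ we take $N=2$, $\alpha=-\sigma_2$. For $n\ge2$ we write $\alpha_j=\bigl[\begin{smallmatrix}0&\mathsf s_j^*\\ \mathsf s_j&0\end{smallmatrix}\bigr]$. We consider solitary waves $\phi_\omega e^{-i\omega t}$, $|\omega|<m$, of the form
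\begin{equation}\label{ansatz}
\phi_\omega=\begin{bmatrix}v(x)\\u(x)\end{bmatrix}\quad(n=1),
\qquad
\phi_\omega=\begin{bmatrix}v(r)\,e\\ iu(r)\,\frac{x\cdot\mathsf s}{r}\,e\end{bmatrix}\quad(n\ge2),
\end{equation}
where $v,u$ are real, $r=|x|$, and $e\in\C^{N/2}$ is a fixed unit vector. Put $S=\phi_\omega^*\beta\phi_\omega=v^2-u^2$. Substituting $\psi=(\phi_\omega+\rho)e^{-i\omega t}$ and keeping the terms linear in $\rho$ gives
\begin{equation}\label{lin}
i\p_t\rho=(D_m-\omega-f(S)\beta)\rho-2f'(S)\Re(\phi_\omega^*\beta\rho)\,\beta\phi_\omega .
\end{equation}
We denote by $A_\omega$ the complexification of the generator of this $\R$-linear equation, acting in $L^2$ with domain $H^1$.

\begin{assumption}\label{ass}
The waves \eqref{ansatz} form a $C^1$ curve in $H^1$, parametrized by $\omega$ in an open interval. The function $f$ is $C^1$ near every value of $S$, and $f'(S)\ge0$. The functions $\phi_\omega$ and $f'(S)|\phi_\omega|^2$ are bounded and tend to zero at infinity.
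\end{assumption}

If $f\in C^1(\R)$ is nondecreasing, this asks only for a $C^1$ family of bounded decaying waves. They may have nodes.

\begin{theorem}\label{t1}
Let $n\ge1$ and let Assumption~\ref{ass} hold. At every $\omega$ with $Q'(\omega)>0$ the solitary wave is linearly unstable: there are eigenvalues
\[
\pm\lambda_\omega\in\sigma_p(A_\omega),\qquad 0<\lambda_\omega\le\sup_x f'(S)|\phi_\omega|^2 .
\]
\end{theorem}

For $n=1$ and $f(s)=|s|^k$ there is, for each $\omega\in(0,m)$, exactly one solitary wave with $v>0$ even and $u$ odd; see Section~\ref{s-1d}. The next two theorems concern these waves, with no symmetry imposed on the perturbations.

\begin{theorem}\label{t2}
Let $n=1$, $f(s)=|s|^k$, $k>0$, and $\omega\in(0,m)$. The following are equivalent:
\begin{enumerate}
\item[(i)] $A_\omega$ has a positive eigenvalue;
\item[(ii)] $Q'(\omega)>0$;
\item[(iii)] $k>2$ and $\omega>\omega_k$, where $\omega_k$ is the unique zero of $Q'$ in $(0,m)$.
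\end{enumerate}
Moreover, $\omega_k\le m\sqrt{k/(2k-2)}$.
\end{theorem}

\begin{theorem}\label{t3}
Let $n=1$ and $f(s)=s$. Then $\sigma(A_\omega)\subset i\R$ for every $\omega\in(0,m)$.
\end{theorem}

\begin{remark}
Let $f(s)=|s|^k$ with $k>2/n$, and $k<2/(n-2)$ if $n\ge3$. By \cite{BC17} (see also \cite[Theorem 2.1]{BC19}), for $\omega$ close to $m$ the waves bifurcating from the Schr\"odinger ground state form a $C^1$ curve in $H^1$, decay exponentially, and satisfy $S\ge|\phi_\omega|^2/2$, $\|\phi_\omega\|_\infty^{2k}=O(m-\omega)$ and $Q'>0$. Thus Theorem~\ref{t1} contains the theorem of \cite{CGG}, including the bound $\lambda_\omega=O(m-\omega)$.
\end{remark}

\begin{remark}
A remark in \cite{CGG} proposes to continue the positive eigenvalue from $\omega=m$ to the first zero of $Q'$, using that it stays simple. Theorem~\ref{t1} gives this conclusion with no information on multiplicities. It also applies to branches that have no nonrelativistic limit, and puts no upper bound on $k$.
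\end{remark}

\begin{remark}
For $k\ne1$, Theorem~\ref{t2} settles the existence of real unstable eigenvalues only. We do not exclude nonreal ones, and we do not prove that $\lambda_\omega$ is unique. For $n\ge2$ the condition $Q'\le0$ should not be expected to imply spectral stability, since nonradial oscillatory instabilities are seen numerically \cite{CKSCL}.
\end{remark}

\section{Nonlinear Dirac and its solitary waves}\label{s-waves}

\subsection{Linearization at a solitary wave}

For $n\ge2$, the spinors of the form \eqref{ansatz} with complex $v,u$ form a subspace that reduces $D_m$ and $\beta$ and is invariant for \eqref{lin}. We identify its real part with $\mathcal X=L^2(\R_+,r^{n-1}dr;\R^2)$. For $n=1$ we put $\mathcal X=L^2(\R;\R^2)$ and $r=x$. From now on $\phi=(v,u)$ and $\beta\phi=(v,-u)$. In $\mathcal X$ we have the self-adjoint operators
\[
L_-=\begin{bmatrix}M-\omega&\p_r+\frac{n-1}{r}\\-\p_r&-M-\omega\end{bmatrix},
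\qquad
L_+=L_--2f'(S)\,\beta\phi\,(\beta\phi)^T,\qquad M=m-f(S).
\]
Every nonzero $H^1$ solution of
\begin{equation}\label{ev}
L_-\eta=\lambda\xi,\qquad L_+\xi=-\lambda\eta
\end{equation}
gives an eigenvector of $A_\omega$. For $n=1$ all eigenvectors arise in this way. The stationary equation and its derivative in $\omega$ read
\begin{equation}\label{dw}
L_-\phi=0,\qquad L_+\p_\omega\phi=\phi .
\end{equation}
The differentiation can be done pointwise for $r\ne0$, since evaluation at such $r$ is continuous on radial $H^1$ functions.

By Weyl's theorem $\sigma_{\rm ess}(L_-)=\R\setminus(-m-\omega,m-\omega)$. Also, $A_\omega$ is a bounded and relatively compact perturbation of a skew-adjoint operator, so its spectrum off $i\R$ consists of eigenvalues.

\subsection{Solitary waves in one dimension}\label{s-1d}

Let $n=1$ and $f(s)=|s|^k$. By scaling we take $m=1$ in all one-dimensional arguments. Existence and uniqueness of the waves are proved in \cite[Lemma 4.1]{CGG}; they satisfy $S>0$ and $\omega(v^2+u^2)=S-S^{k+1}/(k+1)$. Define
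\[
\kappa=\sqrt{1-\omega^2},\quad \tau=\frac{S^k}{k+1},\quad g=1-\tau,\quad h=\frac{2\omega uv}{S},\quad c=\frac g\omega,\quad s=\frac h\omega .
\]
Then $v^2+u^2=Sc$, $2uv=Ss$, $c^2-s^2=1$ and $M=g-k\tau$. The stationary equation gives
\begin{equation}\label{ode}
S'=-2hS,\qquad \tau'=-2kh\tau,\qquad g'=2k\tau h,\qquad h'=2k\tau g,\qquad h^2=g^2-\omega^2,
\end{equation}
and hence the known formula \cite{CKMS}
\begin{equation}\label{tau}
\tau(x)=\frac{\kappa^2}{1+\omega\cosh 2k\kappa x},\qquad \tau_0:=\tau(0)=1-\omega .
\end{equation}
In particular, Assumption~\ref{ass} holds on $(0,1)$.

The spinor $\tilde\phi=(u,v)$ satisfies $L_-\tilde\phi=-2\omega\tilde\phi$ and $\tilde\phi\cdot\beta\phi=0$. The matrix $S^{-1/2}[\phi,\tilde\phi]$ has determinant one and is bounded together with its derivative, so we may use $\phi,\tilde\phi$ as a frame. For $\rho=\rho_1\phi+\rho_2\tilde\phi$ one finds
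\begin{equation}\label{frame}
\begin{gathered}
\phi\cdot\rho=S(c\rho_1+s\rho_2),\qquad \tilde\phi\cdot\rho=S(s\rho_1+c\rho_2),\qquad \beta\phi\cdot\rho=S\rho_1,\\
\phi\cdot L_-\rho=(S\rho_2)',\qquad \tilde\phi\cdot L_-\rho=-S(\rho_1'+2g\rho_2).
\end{gathered}
\end{equation}
In this frame \eqref{ev} becomes
\begin{equation}\label{ev4}
\begin{aligned}
(S\xi_2)'&=2f'(S)S^2\xi_1-\lambda S(c\eta_1+s\eta_2),&\qquad \xi_1'+2g\xi_2&=\lambda(s\eta_1+c\eta_2),\\
(S\eta_2)'&=\lambda S(c\xi_1+s\xi_2),&\qquad \eta_1'+2g\eta_2&=-\lambda(s\xi_1+c\xi_2),
\end{aligned}
\end{equation}
with $S^{1/2}\xi_j,\,S^{1/2}\eta_j\in H^1(\R)$.

The part of the next lemma concerning $k\le2$ is in \cite{ARSV}.

\begin{lemma}\label{l-charge}
If $k\le2$, then $Q'<0$ on $(0,1)$. If $k>2$, there is $\omega_k\in(0,1)$, with $\omega_k^2\le k/(2k-2)$, such that $Q'(\omega)$ has the sign of $\omega-\omega_k$.
\end{lemma}

\begin{proof}
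Put $a=1/k$ and
\[
I(\omega)=\int_0^{1-\omega}\frac{\tau^a\,d\tau}{\sqrt{(1-\tau)^2-\omega^2}}=\int_0^{\operatorname{arccosh}(1/\omega)}(1-\omega\cosh\theta)^a\,d\theta .
\]
Taking $\tau$ as the variable in $Q=\int Sc\,dx$ gives $Q=-(k+1)^aI'$. Now substitute $p=1-(1-\tau)^2$ and use the binomial identity \cite[\S5.4]{GKP}
\[
\frac{\tau^a}{\sqrt{1-p}}=\Big(\frac p2\Big)^a\sum_{j\ge0}\binom{2j+a}{j}\Big(\frac p4\Big)^j .
\]
Termwise integration gives $I=\sum_{j\ge0}b_j\kappa^{e_j}/e_j$, where $e_j=2j+2a+1$, $b_0>0$, and
\[
\frac{b_j}{b_{j-1}}=\frac{(2j+a)(2j+a-1)}{2j(2j+2a-1)}=1-\frac{a(1-a)}{2j(2j+2a-1)} .
\]
Since $\p_\omega^2\kappa^e=e\bigl(e-2-(e-1)\kappa^2\bigr)\kappa^{e-4}$, we obtain
\[
\kappa^{3-2a}I''=(2a-1)b_0+\sum_{j\ge1}\Big(1-\frac{a(1-a)}{2j}\Big)b_{j-1}\kappa^{2j}.
\]
All coefficients in the sum are positive, which settles the case $a\ge1/2$. If $a<1/2$, then $b_j$ decreases to a positive limit. The right-hand side therefore increases from a negative value to $+\infty$ as $\kappa$ goes from $0$ to $1$, and it is at most $b_0(2a-1+\kappa^2/\omega^2)$. At its zero, $\kappa^2/\omega^2\ge1-2/k$.
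\end{proof}

\section{Linear instability of solitary waves with increasing charge}\label{s-inst}

\begin{proof}[Proof of Theorem~\ref{t1}]
For real scalar functions $w\in L^2$ (radial if $n\ge2$), put $Bw=\sqrt{2f'(S)}\,w\,\beta\phi\in\mathcal X$. Then $L_+=L_--BB^*$. For $\lambda>0$ define
\[
K(\lambda)=B^*L_-(L_-^2+\lambda^2)^{-1}B .
\]
This operator is self-adjoint and norm-continuous in $\lambda$, and $\|K(\lambda)\|\le\|B\|^2/(2\lambda)$. It is compact, because $B^*$ is multiplication by a bounded function vanishing at infinity and $L_-(L_-^2+\lambda^2)^{-1}$ maps into $H^1$.

Let $P_0$ be the orthogonal projection onto $\ker L_-$. Zero is isolated in $\sigma(L_-)$, so as $\lambda\to0$ the operator $K(\lambda)$ converges in norm to
\[
K(0)=B^*L_-^{-1}(1-P_0)B .
\]
We test $K(0)$ on $w=B^*\p_\omega\phi$. By \eqref{dw}, $L_-\p_\omega\phi=\phi+Bw$. Hence
\[
P_0Bw=-\phi,\qquad L_-^{-1}(1-P_0)Bw=(1-P_0)\p_\omega\phi,
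\]
and so
\[
(w,K(0)w)=(Bw,\p_\omega\phi)-(P_0Bw,\p_\omega\phi)=\|w\|^2+\tfrac12Q'(\omega).
\]
If $Q'(\omega)>0$, then $\sup\sigma(K(0))>1$. By continuity, $\sup\sigma(K(\lambda))=1$ for some $\lambda\in(0,\|B\|^2/2]$. By compactness, $K(\lambda)w_1=w_1$ for some $w_1\ne0$. Set
\[
\xi=L_-(L_-^2+\lambda^2)^{-1}Bw_1,\qquad \eta=\lambda(L_-^2+\lambda^2)^{-1}Bw_1 .
\]
Then $B^*\xi=w_1\ne0$, $L_-\eta=\lambda\xi$, and $L_+\xi=L_-\xi-Bw_1=-\lambda\eta$. Thus $\lambda$ is an eigenvalue, and $(\xi,-\eta)$ is an eigenvector for $-\lambda$.
\end{proof}

\section{Absence of real eigenvalues in one dimension}\label{s-real}

\begin{proposition}\label{p-real}
Let $n=1$, $f(s)=|s|^k$, $k>0$. If $Q'(\omega)\le0$, then $A_\omega$ has no positive eigenvalue.
\end{proposition}

We will write the eigenvalue problem as the equation for critical points of a quadratic form, and split the space into a positive and a negative subspace for this form.

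\subsection{A Sturm--Liouville form}

Introduce
\[
\varrho=\frac Sc,\qquad b=\frac{k\tau}{g},\qquad d=cf'(S)S,\qquad
\mathcal A=-\varrho^{-1}\p_x\varrho\,\p_x,\qquad
\av{U}=\frac{\int U\varrho\,dx}{\int\varrho\,dx},\qquad \bar b=\av b .
\]
The functions $b$ and $d$ are positive and bounded. From \eqref{ode},
\begin{equation}\label{ids}
\varrho'=-2h(1+b)\varrho,\qquad (\varrho s)'=2\omega\varrho\,(b-s^2)=2\omega\varrho\,(1+b)-2\omega Sc .
\end{equation}
In particular $\bar b=\av{s^2}=\av{c^2}-1$. On the space $\mathcal H$ of real functions with $\av{U^2+U'^2}<\infty$, consider the forms
\[
\mathfrak a[U]=\av{U'^2-4\omega dU^2},\qquad
\mathfrak p[U]=\mathfrak a[U]-\frac{4\omega^2}{\bar b}\av{(1+b)U}^2,\qquad
\mathfrak q[U]=\av{(2+b)U^2}-\frac{1}{\bar b}\av{(1+b)U}^2 .
\]

\begin{lemma}\label{l-hyp}
If $Q'(\omega)\le0$, there is a closed hyperplane $\mathcal W\subset\mathcal H$, not containing the constant $1$, such that $\mathfrak p[U]\ge0$ and $\mathfrak q[U]>0$ for all nonzero $U\in\mathcal W$.
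\end{lemma}

\begin{proof}
\emph{Step 1: $\mathfrak p$ has at most one negative direction.} The first components of $\p_x\phi$ and $\p_\omega\phi$ in the frame are $-h$ and $\chi=\p_\omega S/(2S)\in\mathcal H$. Apply \eqref{frame} to $L_+\p_x\phi=0$ and to $L_+\p_\omega\phi=\phi$. The second component of $\p_\omega\phi$ is then $-(\chi'+s)/(2g)$. Eliminating the second components and using \eqref{ids}, we get
\[
(\mathcal A-4\omega d)h=0,\qquad(\mathcal A-4\omega d)\chi=2\omega(1+b),\qquad
\tfrac12Q'=\int\Big((1+b)\chi-\frac{s^2}{2\omega}\Big)\varrho\,dx .
\]
Thus $\delta:=2\omega\av{(1+b)\chi}-\bar b\le0$.

Since $h$ vanishes only at the origin, $\mathfrak a[U]=\av{h^2((U/h)')^2}\ge0$ for $U\in C_c^\infty(\R\setminus\{0\})$. By density, $\mathfrak a[U]\ge0$ whenever $U(0)=0$. With $t=2\omega\av{(1+b)U}/\bar b$ we have
\[
\mathfrak p[U]=\mathfrak a[U-t\chi]-\delta t^2 .
\]
So $\mathfrak p\ge0$ on the subspace $\{U(0)=t\chi(0)\}$, which has codimension at most one.

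\emph{Step 2: an explicit negative direction.} Put
\[
H=\frac14\int_0^1\frac{t^k\,dt}{(1-t^k\tau)^2},\qquad \dot H=k\tau\,\p_\tau H\ge0,\qquad F=H+2h\int_0^x\dot H\,dx'>0 .
\]
Then $F\in\mathcal H$, and
\[
\dot H+(k+1)H=\frac1{4g^2},\qquad H\le\frac1{4(k+1)g^2},\qquad H'=-2h\dot H .
\]
It follows that $\varrho h^2(F/h)'=-\varrho Hh'=-2\omega kS\tau H$, and the derivative of this function is $\varrho hb$. Therefore $(\mathcal A-4\omega d)F=-b$, and $\mathfrak p[F]\le-\av{bF}<0$. By Step 1, $\mathfrak p\ge0$ on the $\mathfrak p$-orthogonal complement of $F$, which is
\[
\mathcal W=\bigl\{U:\ \av{(1+b)U}+\theta\av{bU}=0\bigr\},\qquad \theta=\frac{\bar b}{4\omega^2\av{(1+b)F}}>0 .
\]
Clearly $1\notin\mathcal W$. Integrating by parts with \eqref{ids}, and then using Jensen's inequality,
\[
\av{(1+b)F}=\av{(1+b)H+\dot H}\ge\Big\langle\frac1{4g^2}-kH\Big\rangle\ge\frac{\av{g^{-2}}}{4(k+1)}\ge\frac1{4(k+1)\omega^2(1+\bar b)} .
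\]
Hence $\theta\le(k+1)\bar b(1+\bar b)$.

\emph{Step 3: positivity of $\mathfrak q$.} Let $U\in\mathcal W$ and $I=\av{bU}$. Then $\av U=-(1+\theta)I$ and $\av{(1+b)U}=-\theta I$. If $I=0$, then $\mathfrak q[U]=\av{(2+b)U^2}$. In general, the Cauchy--Schwarz inequality gives
\[
\mathfrak q[U]\ge\bigl(2\bar b(1+\theta)^2+1-\theta^2\bigr)I^2/\bar b .
\]
So it suffices to show that $\theta(1-2\bar b)<1+2\bar b$. This is obvious if $\bar b\ge1/2$.

If $k\ge8$, then $\omega^2\le4/7$ by Lemma~\ref{l-charge}. Since
\[
\omega^2\bar b=\av{h^2}\ge\kappa^2-2\av\tau\ge\kappa^2-2\bar b/k,
\]
we get $\bar b\ge12/23>1/2$. If $k<8$ and $\bar b<1/2$, then $\theta\le9\bar b(1+\bar b)$, and it is enough that $1-7\bar b+9\bar b^2+18\bar b^3>0$. As $18\bar b^3\ge\frac{27}8\bar b-\frac9{16}$, this polynomial is at least $9\bar b^2-\frac{29}8\bar b+\frac7{16}$, which has negative discriminant.
\end{proof}

\subsection{Proof of Proposition~\ref{p-real}}

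Let $(\xi,\eta)$ be a real solution of \eqref{ev} with $\lambda>0$. Put $z=\lambda^2$, $D=z+4\omega^2$ and $\zeta_j=\xi_j+i\eta_j$. The right column of \eqref{ev4} gives
\begin{equation}\label{z2}
\zeta_2=-\frac{\zeta_1'+i\lambda s\zeta_1}{(2\omega+i\lambda)c}.
\end{equation}
Inserting this in the left column and using \eqref{ids}, we find
\[
(\mathcal A+z)\zeta_1=2i\omega\lambda(1+b)\zeta_1+2(2\omega+i\lambda)d\,\xi_1 .
\]
In terms of $U=\xi_1$ and $Y=(2\omega\lambda\eta_1-z\xi_1)/D$, both in $\mathcal H$, this reads
\[
\bigl(\mathcal A-4\omega d+z(2+b)\bigr)U+D(1+b)Y=0,\qquad(\mathcal A-zb)Y=z(1+b)U .
\]
These equations say that $(U,Y)$ lies in the kernel of the quadratic form
\[
\mathfrak F[U,Y]=\mathfrak a[U]+z\av{(2+b)U^2}+2D\av{(1+b)UY}+D\av{bY^2}-\frac Dz\av{Y'^2}.
\]
For $V\in\mathcal H$ and a constant $t$, direct substitution gives
\begin{align*}
\mathfrak F[-V,V]&=-\frac{4\omega^2}z\av{V'^2}-4\omega\av{dV^2}-4\omega^2\av{(2+b)V^2},\\
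\mathfrak F[V,t]&=\mathfrak p[V]+z\mathfrak q[V]+D\bar b\Big(t+\frac{\av{(1+b)V}}{\bar b}\Big)^2 .
\end{align*}
The first expression is negative definite. By Lemma~\ref{l-hyp}, the second is positive definite on $\mathcal W\times\R$.

Choose $t$ so that $U+Y-t\in\mathcal W$, and write $(U,Y)=E_++E_-$ with $E_+=(U+Y-t,\,t)$ and $E_-=(t-Y,\,Y-t)$. Pairing $(U,Y)$ with $E_+-E_-$ gives $\mathfrak F[E_+]=\mathfrak F[E_-]$, so $E_\pm=0$. Thus $\zeta_1=0$, and $\zeta_2=0$ by \eqref{z2}. \qed

\medskip
Theorem~\ref{t1}, Lemma~\ref{l-charge} and Proposition~\ref{p-real} together prove Theorem~\ref{t2}.

\section{Spectral stability in the Gross--Neveu model}\label{s-gn}

In this section $n=k=m=1$, and
\[
T=\tau^2,\qquad T_0=\tau_0^2=(1-\omega)^2,\qquad T'=-4hT .
\]
We reduce \eqref{ev} to a system whose only potential is $T$. We then show that, as $\omega$ varies, nonreal eigenvalues can come neither from $\omega=1$, nor from infinity, nor from the real axis in the variable $z=\lambda^2$.

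\subsection{The reduced system}

\begin{lemma}\label{l-red}
Let $\lambda\notin i\R$ be an eigenvalue of $A_\omega$, and put $z=\lambda^2$, $P=z(z+4\omega^2)$. Then there is a nonzero solution $(X,\Phi)\in H^2(\R,\C^2)$ of
\begin{equation}\label{red}
X''=(\kappa^2-T+2z)X-\Phi,\qquad \Phi''=(\kappa^2+3T)\Phi+PX .
\end{equation}
\end{lemma}

\begin{proof}
Put $a_1=c\eta_1+s\eta_2$ and $a_2=s\eta_1+c\eta_2$. By \eqref{ode}, the system \eqref{ev4} becomes
\begin{align*}
\xi_1'&=-2g\xi_2+\lambda a_2,& a_1'&=2ha_1-2(g-\tau)a_2-\lambda\xi_2,\\
\xi_2'&=2h\xi_2+4\tau\xi_1-\lambda a_1,& a_2'&=\lambda\xi_1+2\tau a_1 .
\end{align*}
Define
\[
q=2\tau\xi_1+2h\xi_2-\lambda a_1,\qquad p=2ga_2-2ha_1+\lambda\xi_2,\qquad r=\lambda\xi_1+hp .
\]
(The function $Sq$ is the first variation of the momentum flux.) Differentiating, with $\tau'=-g'=-2h\tau$, $h'=2g\tau$ and $g+\tau=1$, we get
\[
q'-2hq=\lambda p,\qquad p'-2hp=\lambda(q+2\xi_1),\qquad \xi_1''=(z+8\tau^2-4\tau)\xi_1-2q .
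\]
Hence $r'-2hr=\lambda\xi_1'+2g\tau p+\lambda hq$. One more differentiation gives
\[
(q'-2hq)'=zq+2\lambda r,\qquad(r'-2hr)'=(z+4T)r-2\lambda(\omega^2+T)q .
\]
For any function $F$,
\[
(S^{1/2}F)''=S^{1/2}\bigl((F'-2hF)'+(h^2+h')F\bigr),\qquad h^2+h'=\kappa^2-T .
\]
Therefore $X=S^{1/2}q$ and $\Phi=S^{1/2}(zq-2\lambda r)$ solve \eqref{red}. They belong to $L^2$, hence to $H^2$.

If $X=0$, then successively $q=0$, $p=0$, $\xi_1=0$. It follows that $\lambda a_1=2h\xi_2$ and $\lambda a_2=2g\xi_2$, so $0=\lambda p=(z+4\omega^2)\xi_2$. Thus the eigenvector vanishes.
\end{proof}

We call $z\in\C\setminus(-\infty,0]$ an \emph{eigenvalue of \eqref{red}} if there is a nonzero $H^2$ solution. Our goal is to show that there are none.

\subsection{Location of the eigenvalues}

\begin{lemma}\label{l-loc}
Every eigenvalue $z$ of \eqref{red} is nonreal and satisfies $\Re z\le-(1+\omega^2)$. If $\omega\ge1/2$, then also $\Re P\ge\frac23\kappa^4$.
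\end{lemma}

\begin{proof}
Let $\mathfrak h_1=-\p_x^2+\kappa^2+3T\ge\kappa^2$ and $\mathfrak h_2=\mathfrak h_1-4T\ge0$. Normalize $\|X\|=1$, and put $Y=\mathfrak h_1^{-1}X$ and $a=(X,Y)\in(0,\kappa^{-2}]$. Then $\Phi=-PY$ and
\begin{equation}\label{pencil}
(\mathfrak h_2+2z)X=-PY .
\end{equation}
Pairing with $X$ gives
\[
az^2+(2+4\omega^2a)z+(X,\mathfrak h_2X)=0 .
\]
So $z$ is not positive. It is therefore nonreal, and $\Re z=-1/a-2\omega^2\le-(1+\omega^2)$.

Pairing \eqref{pencil} with $Y$ gives $1-4(Y,TX)+2za=-P\|Y\|^2$. Since $\|Y\|^2\le a/\kappa^2\le\kappa^{-4}$,
\[
\|Y\|^2\Re P\ge1+4\omega^2a-\frac{4T_0\sqrt a}{\kappa}\ge1-\frac{T_0^2}{\omega^2\kappa^2},
\]
and the last expression is at least $2/3$ for $\omega\ge1/2$.
\end{proof}

The eigenvalues come in conjugate pairs, so we may write $z=-\nu^2$ with $\Re\nu>1$ and $\Im\nu>0$. The functions
\[
y_1=\nu(\nu+2\omega)X+\Phi,\qquad y_2=-\nu(\nu-2\omega)X-\Phi
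\]
satisfy
\begin{equation}\label{diag}
y_j''=\mu_j^2y_j+F_j,\qquad
\begin{aligned}
\mu_1^2&=1-(\nu+\omega)^2,& F_1&=T\bigl(3y_1-(\tfrac\nu\omega+2)(y_1+y_2)\bigr),\\
\mu_2^2&=1-(\nu-\omega)^2,& F_2&=T\bigl(3y_2+(\tfrac\nu\omega-2)(y_1+y_2)\bigr).
\end{aligned}
\end{equation}
We choose $\Re\mu_j>0$; then $\Im\mu_j<0$. An $H^2$ solution obeys
\begin{equation}\label{int}
y_j(x)=-\frac1{2\mu_j}\int_\R e^{-\mu_j|x-x'|}F_j\,dx',\qquad
y_j'+\mu_jy_j=-\int_x^\infty e^{-\mu_j(x'-x)}F_j\,dx' .
\end{equation}
Below, $\|y\|=\max_j\|y_j\|_\infty$.

\begin{lemma}\label{l-ends}
For each $\omega_0>0$, the eigenvalues of \eqref{red} are bounded uniformly in $\omega\in[\omega_0,1)$. There are no eigenvalues when $\omega$ is sufficiently close to $1$.
\end{lemma}

\begin{proof}
Let $|\nu|$ be large, so that $\mu_j=-i\nu+O(1)$, and put $G_j=y_j'+\mu_jy_j$. Writing $\mu_ly_l=G_l-y_l'$ and integrating by parts,
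\[
(\mu_j+\mu_l)\int_x^\infty e^{-\mu_j(x'-x)}Ty_l\,dx'=T(x)y_l(x)+\int_x^\infty e^{-\mu_j(x'-x)}(TG_l+T'y_l)\,dx' .
\]
With \eqref{int} this gives $|G(x)|\le C\|y\|+C\int_x^\infty T|G|$ for all $x\in\R$. The norms $\|T\|_{L^1}$ and $\|T'\|_{L^1}$ are bounded for $\omega\ge\omega_0$, so Gronwall's inequality yields $\|y_j'+\mu_jy_j\|_\infty\le C\|y\|$. By reflection the same bound holds for $y_j'-\mu_jy_j$. Hence $|\nu|\,\|y\|\le C\|y\|$, which proves the first claim.

Suppose now that eigenvalues exist along a sequence $\omega\to1$. By \eqref{tau}, $\|T\|_{L^1}=O(\kappa^3)$ and $\int|x|T=O(\kappa^2)$. Since $\nu$ is bounded and $|\mu_1|\ge1$, \eqref{int} gives $\|y_1\|_\infty=O(\kappa^3)\|y\|$. So $\|y\|=\|y_2\|_\infty$, and \eqref{int} then gives $|\mu_2|\le C\|T\|_{L^1}$. Consequently $\nu\to2$ and $F_2=T(3y_2+o(\|y\|))$.

From $|e^{-\mu_2|x-x'|}-e^{-\mu_2(|x|+|x'|)}|\le2|\mu_2||x'|$ we obtain
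\[
y_2(x)=e^{-\mu_2|x|}y_2(0)+O(\kappa^2)\|y\| .
\]
We may thus normalize $y_2(0)=1$, and then $\|y\|\to1$. Now \eqref{int} at $x=0$ reads
\[
-2\mu_2=3\int e^{-2\mu_2|x|}T\,dx+o(\|T\|_{L^1})=(3+o(1))\|T\|_{L^1},
\]
which contradicts $\Re\mu_2>0$.
\end{proof}

\subsection{Absence of radiating solutions}\label{s-rad}

Now let $\nu$ be real, with $\nu>\max(1,2\omega)$. The limiting values of the $\mu_j$ are $\mu_1=-ip_1$ and either $\mu_2\ge0$ (if $\nu\le1+\omega$) or $\mu_2=-ip_2$ (if $\nu>1+\omega$), where $p_1>p_2>0$. We call a solution of \eqref{diag} \emph{radiating} if it is bounded on $\R_+$ and $y_j'+\mu_jy_j\to0$ as $x\to+\infty$ for $j=1,2$.

\begin{proposition}\label{p-rad}
For $\nu>\max(1,2\omega)$ there is no nonzero radiating solution that is even or odd.
\end{proposition}

Here $P>0$, and $\zeta=(\sqrt P\,X,\Phi)$ solves the real system
\begin{equation}\label{zeta}
J\zeta''=-\Pi(T)\zeta,\qquad J=\begin{bmatrix}1&0\\0&-1\end{bmatrix},\qquad
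\Pi(T)=\begin{bmatrix}2\nu^2-\kappa^2+T&\sqrt P\\ \sqrt P&\kappa^2+3T\end{bmatrix}.
\end{equation}
For a symmetric matrix $G$ we write $G[\zeta]=\zeta\cdot G\zeta$. Along real solutions, the function
\begin{equation}\label{sonin}
\Sigma=J[\zeta']+\Pi(T)[\zeta]\qquad\text{satisfies}\qquad \Sigma'=T'\,(\zeta_1^2+3\zeta_2^2).
\end{equation}
So $\Sigma$ is strictly decreasing on $\R_+$ unless $\zeta=0$. The next lemma turns one radiating solution into a sign condition on a whole plane of solutions.

\begin{lemma}\label{l-plane}
Suppose that there is a nonzero radiating solution which is even or odd. Then every real solution of \eqref{zeta} of the same parity is bounded, together with its derivative, and has $\Sigma(+\infty)\ge0$.
\end{lemma}

\begin{proof}
Put $Y_1=\sqrt{(\nu-2\omega)/(4\omega)}\,y_1$ and $Y_2=\sqrt{(\nu+2\omega)/(4\omega)}\,y_2$. Then
\[
J[\zeta]=Y_1^2-Y_2^2,\qquad \Pi(0)[\zeta]=-\mu_1^2Y_1^2+\mu_2^2Y_2^2 .
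\]
As $T$ decays exponentially, Levinson's theorem \cite[Ch.~1]{Eastham} provides a basis of solutions $Y$ that, with their derivatives, are asymptotic to $e^{\pm\mu_1x}(1,0)$ and $e^{\pm\mu_2x}(0,1)$. If $\mu_2=0$, the last pair is replaced by $(0,1)$ and $(0,x)$. The Wronskian $W(\zeta,\tilde\zeta)=\zeta\cdot J\tilde\zeta'-\zeta'\cdot J\tilde\zeta$ is constant, and it vanishes for two solutions of the same parity. The radiating solution $\zeta$ is a combination, with coefficients $(c_1,c_2)\ne0$, of the basis solutions asymptotic to $e^{-\mu_1x}(1,0)$ and $e^{-\mu_2x}(0,1)$.

Let $\nu>1+\omega$. Then $W(\bar\zeta,\zeta)=0$ gives $p_1|c_1|^2=p_2|c_2|^2\ne0$. So $\Re\zeta$ and $\Im\zeta$ are linearly independent and span the plane of real solutions of this parity. For the solution $\Re(a\zeta)$, $a\in\C$, we find
\[
\Sigma(+\infty)=|a|^2\bigl(p_1^2|c_1|^2-p_2^2|c_2|^2\bigr)=|a|^2p_1|c_1|^2(p_1-p_2)\ge0 .
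\]

Let $\nu\le1+\omega$. Then $W(\bar\zeta,\zeta)=0$ gives $c_1=0$. Any solution $\tilde\zeta$ of the same parity has $W(\zeta,\tilde\zeta)=0$, so it does not contain the unbounded basis solution. For such a real solution, $\Sigma(+\infty)=\lim(Y_1'^2+p_1^2Y_1^2)\ge0$.
\end{proof}

This already excludes odd solutions: the data $\zeta(0)=0$, $\zeta'(0)=(0,1)$ give $\Sigma(0)=-1$. For even solutions we have to modify $\Sigma$. For $T\ge0$ put
\[
\Gamma(T)=\sqrt{(\nu^2+2T)^2-P}=2\sqrt{\nu^2(\omega^2+T)+T^2},\qquad
\gamma(T)=\kappa^2-\nu^2+\Gamma(T)-2T .
\]
The function $\gamma$ is increasing and concave, and $\gamma(0)=\mu_2^2$. The matrix $\Pi(T)+VJ$ has positive trace and determinant $\Gamma^2-(V-\kappa^2+\nu^2-T)^2$. Since $\kappa^2-\nu^2+T-\Gamma<0$, we have for $V\ge0$:
\begin{equation}\label{psd}
\Pi(T)+VJ\ge0\iff V\le3T+\gamma(T).
\end{equation}
If $3T_0+\gamma(T_0)\le0$, then $\det\Pi(T_0)\le0$. Some nonzero even solution then has $\Sigma(0)\le0$, hence $\Sigma(+\infty)<0$, and Lemma~\ref{l-plane} excludes even radiating solutions. We therefore assume from now on that
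\begin{equation}\label{evan}
3T_0+\gamma(T_0)>0 .
\end{equation}

Given $\ell>-3T_0$, let $V=(3T+\ell)_+$. Let $R$ be a positive bounded solution of $R''=VR$ on $\R_+$, and put $w=-R'/R\ge0$. Then $w'=w^2-V$, and $w>0$ exactly where $V>0$.

\begin{lemma}\label{l-crit}
There is no nonzero even radiating solution if, for some $\ell>-3T_0$,
\[
\text{\rm(a)}\quad \gamma(T_e)\ge\ell\ \text{ wherever }V>0,\ \text{ with }T_e:=T+\frac{|T'|}{4w};
\qquad\quad
\text{\rm(b)}\quad w(0)^2>\gamma(T_0)-\ell .
\]
\end{lemma}

\begin{proof}
Let $\mathcal N=\Pi(T)+VJ$ and $\Sigma_R=J[R\zeta'-R'\zeta]+R^2\mathcal N[\zeta]$. From $J(R\zeta'-R'\zeta)'=-R\mathcal N\zeta$ we get
\[
\Sigma_R'=R^2(\mathcal N'-4w\mathcal N)[\zeta].
\]
Where $V=0$, this is $\le0$ by \eqref{sonin}. Where $V>0$, it equals
\[
-4wR^2\bigl(\Pi(T_e)+(3T_e+\ell)J\bigr)[\zeta],
\]
which is $\le0$ by (a) and \eqref{psd}.

If an even radiating solution existed, Lemma~\ref{l-plane} would give $\Sigma_R(+\infty)\ge0$ for all real even $\zeta$. Indeed, $R,R'\to0$ if $\ell>0$, while $\Sigma_R(+\infty)=R(+\infty)^2\,\Sigma(+\infty)$ if $\ell\le0$. Hence
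\[
0\le\Sigma_R(0)=R(0)^2\bigl(\Pi(T_0)+(3T_0+\ell+w(0)^2)J\bigr)[\zeta(0)]\qquad\text{for all }\zeta(0)\in\R^2 .
\]
By \eqref{psd}, this contradicts (b).
\end{proof}

\begin{lemma}\label{l-gain}
If $\ell\ge0$, then $w(0)^2\ge\frac{12}5T_0^2/\kappa^2$. If $2\omega<\nu\le1+\omega$, then $\gamma(T_0)-\gamma(0)<\frac{12}5T_0^2/\kappa^2$.
\end{lemma}

\begin{proof}
Put $t=\sqrt{1-\tau/\tau_0}$ and $\sigma=\tau/(1+\omega)\in(0,1)$. Since $h^2=(\tau_0-\tau)(1+\omega-\tau)$, we have $t'=\kappa(1-t^2)\sqrt{1-\sigma}$ on $\R_+$. Let
\[
\underline w=a\,\frac{T_0}\kappa(1-t)^2(2+t),\qquad a=\sqrt{3/5}.
\]
Then $-\underline w'=3aT\sqrt{1-\sigma}$. Also $\underline w^2\le4a^2T\sigma$, because $(1-t)^4(2+t)^2\le4(1-t^2)^3$. Therefore
\[
\underline w^2-\underline w'\le\bigl(4a^2\sigma+3a\sqrt{1-\sigma}\bigr)T\le\bigl(4a^2+\tfrac9{16}\bigr)T\le3T\le V .
\]
So $(w-\underline w)\exp\bigl(-\int_0^x(w+\underline w)\bigr)$ is nonincreasing, and its limit at infinity is nonnegative. Thus $w(0)\ge\underline w(0)=2aT_0/\kappa$.

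For the second claim, $\Gamma(T_0)^2-(2T_0+2\nu\omega)^2=4\nu T_0(\nu-2\omega)>0$. Hence
\[
\gamma(T_0)-\gamma(0)=\Gamma(T_0)-2T_0-2\nu\omega\le\frac{\nu T_0(\nu-2\omega)}{\nu\omega+T_0}\le\frac{(1+\omega)\tau_0^3}{1-\omega+2\omega^2},
\]
since the middle fraction increases with $\nu$. The right-hand side is less than $\frac{12}5\tau_0^3/(1+\omega)=\frac{12}5T_0^2/\kappa^2$, because $19\omega^2-22\omega+7>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p-rad}]
It remains to find $\ell$ as in Lemma~\ref{l-crit}. If $\nu\le1+\omega$, take $\ell=\gamma(0)\ge0$. Then (a) holds because $\gamma$ increases, and (b) is Lemma~\ref{l-gain}.

Let $\nu>1+\omega$. We take $\ell=-3T_1$, where $T_1=(1-\epsilon)T_0$ and $\epsilon\in(0,1]$ is to be chosen. As $h$ increases, $T(x')\le T(x)e^{-4h(x)(x'-x)}$ for $x'>x$. So for $x>0$ with $T(x)>T_1$,
\[
w\le\int_x^\infty V\le\frac3{4h}\Big(T-T_1-T_1\log\frac T{T_1}\Big)\le\frac{3(T-T_1)^2}{4hT}\le\frac{3\epsilon^2T}{4h},
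\]
the logarithmic term being absent if $T_1=0$. Thus $T_e\ge T+4h^2/(3\epsilon^2)$. With $\delta=\tau_0-\tau\ge0$ we have $T=(\tau_0-\delta)^2$ and $h^2=\delta^2+2\omega\delta$. Minimizing over $\delta$ gives
\begin{equation}\label{Te}
T_e\ge T_\epsilon^*:=T_0-\Delta_\epsilon,\qquad
\Delta_\epsilon=\frac{3\epsilon^2(1-\vartheta)_+^2}{4+3\epsilon^2}\,T_0,\qquad \vartheta=\frac{4\omega}{3\epsilon^2\tau_0}.
\end{equation}
Hence (a) holds as soon as $E(\epsilon):=\gamma(T_\epsilon^*)+3(1-\epsilon)T_0\ge0$. The function $E$ is continuous, and $E(0+)>0$ by \eqref{evan}.

\emph{Case 1: $E(1)\ge0$.} Take $\epsilon=1$, so $\ell=0$. The number $\gamma(T_0)$ decreases with $\nu$, since
\[
\frac{\p\gamma(T_0)}{\p(\nu^2)}=-1+\frac{2(\omega^2+T_0)}{\Gamma(T_0)}\le-1+\frac{\sqrt{\omega^2+T_0}}{\nu}<0 .
\]
At $\nu=1+\omega$ we have $\gamma(0)=0$. So Lemma~\ref{l-gain} gives $\gamma(T_0)<\frac{12}5T_0^2/\kappa^2\le w(0)^2$, which is (b).

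\emph{Case 2: $E(1)<0$.} Choose $\epsilon\in(0,1)$ with $E(\epsilon)=0$, and write $T^*=T^*_\epsilon$. Then $\ell=\gamma(T^*)$, and (b) reads $w(0)^2>\gamma(T_0)-\gamma(T^*)$. This is obvious if $\Delta_\epsilon=0$. So let $\vartheta<1$, which forces $\omega<3/7$. We will show that
\begin{equation}\label{53}
\gamma(T_0)-\gamma(T^*)\le\tfrac53\Delta_\epsilon<w(0)^2 .
\end{equation}

Since $\Delta_\epsilon\le\Delta_1$, we have $T^*\ge\frac47-\frac43\omega^2\ge\frac25\kappa^2$. Moreover $3T^*+\gamma(T^*)=3(\epsilon T_0-\Delta_\epsilon)\ge0$, and so
\[
\Gamma(T^*)\ge\nu^2-\kappa^2-T^*\ge\nu^2-\tfrac72T^* .
\]
With $j=\nu^2/T^*$, it follows that $\Gamma(T^*)/T^*\ge\max\bigl(j-\frac72,\,2\sqrt{j+1}\bigr)$. Use the first bound for $j\ge10.1$ and the second for $j\le10.1$. In both cases $(\nu^2+2T^*)/\Gamma(T^*)\le11/6$, that is, $\gamma'(T^*)\le5/3$. Concavity of $\gamma$ gives the first inequality in \eqref{53}.

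For the second, define $x_*>0$ by $T(x_*)=(1-\epsilon/2)T_0$. On $[0,x_*]$ we have $V\ge V_*:=\frac32\epsilon T_0$, and $w(x_*)\ge0$. Comparison for the Riccati equation gives $w(0)\ge\sqrt{V_*}\tanh(\sqrt{V_*}\,x_*)$. Since $\coth^2a\le1+a^{-2}$,
\[
w(0)^{-2}\le V_*^{-1}+V_*^{-2}x_*^{-2}.
\]
By \eqref{tau}, $\frac{2\omega}{1+\omega}\sinh^2\kappa x_*=(1-\epsilon/2)^{-1/2}-1\ge\epsilon/4$. Using $\kappa^2=T_0+2\omega\tau_0$ and $\omega\tau_0=\frac34\epsilon^2\vartheta T_0$, we get
\[
x_*^{-2}\le\kappa^2\coth^2\kappa x_*\le\kappa^2+\frac{8\omega\tau_0}\epsilon\le T_0\bigl(1+\tfrac{15}2\epsilon\vartheta\bigr).
\]
Finally, $(1-\vartheta)^2(1+5\vartheta)\le\frac{32}{25}$ on $[0,1]$, so
\[
\frac{\Delta_\epsilon}{w(0)^2}\le(1-\vartheta)^2\,\frac{\frac43+2\epsilon(1+5\vartheta)}{4+3\epsilon^2}\le\frac{\frac43+\frac{64}{25}\epsilon}{4+3\epsilon^2}<\frac35 .
\]
The last inequality holds because $\frac95\epsilon^2-\frac{64}{25}\epsilon+\frac{16}{15}$ has negative discriminant. This proves \eqref{53} and the proposition.
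\end{proof}

\subsection{Continuation in the frequency}

\begin{proof}[Proof of Theorem~\ref{t3}]
At $T=0$, the symbol of \eqref{red} has determinant $(p^2+\kappa^2+z)^2+4\omega^2z$, which does not vanish for $p\in\R$ and $z\notin(-\infty,0]$. For these $z$, the system \eqref{red} therefore defines a family of Fredholm operators $H^2\to L^2$ of index zero. The family is analytic in $z$ and norm-continuous in $\omega$, and it is invertible for $z>0$ by Lemma~\ref{l-loc}. Its eigenvalues are thus isolated, and by the operator version of Rouch\'e's theorem \cite{GS} they persist under small changes of $\omega$. So the set $\mathcal O$ of those $\omega\in(0,1)$ for which \eqref{red} has an eigenvalue is open.

Suppose that $\mathcal O\ne\emptyset$, and let $\omega_*=\sup\mathcal O$. By Lemma~\ref{l-ends}, $\omega_*<1$, and so $\omega_*\notin\mathcal O$. Take a sequence $\omega\to\omega_*$ in $\mathcal O$, with eigenvalues $z=-\nu^2$. By Lemma~\ref{l-ends} we may assume that $\nu\to\nu_*$.

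The limit $\nu_*$ is real, since otherwise $-\nu_*^2$ would be an eigenvalue at $\omega_*$. By Lemma~\ref{l-loc}, $\nu_*^2\ge1+\omega_*^2$. This gives $\nu_*>2\omega_*$ if $\omega_*\le1/2$. If $\omega_*>1/2$, the same inequality follows from the bound on $\Re P$ in that lemma.

As $T$ is even, we may choose the eigenfunctions $y$ all even or all odd, with $\|y\|=1$. By \eqref{int},
\begin{equation}\label{radb}
|y_j'(x)+\mu_jy_j(x)|\le C\int_x^\infty T
\end{equation}
uniformly along the sequence. Since $\Re\mu_j>0$, this implies
\[
|y_j(x)|\le|y_j(x_0)|+C\int_{x_0}^\infty\!\int_{x'}^\infty T\qquad\text{for }x\ge x_0 .
\]
Hence $\max_j\sup_{[0,x_0]}|y_j|\ge1/2$ for a fixed large $x_0$. A subsequence therefore converges in $C^1_{\rm loc}$ to a nonzero bounded solution of \eqref{diag} at $(\omega_*,\nu_*)$. This solution is even or odd, and it is radiating by \eqref{radb}. That contradicts Proposition~\ref{p-rad}.

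Thus $\mathcal O$ is empty. By Lemma~\ref{l-red}, $A_\omega$ has no eigenvalue off the imaginary axis, and Theorem~\ref{t3} is proved.
\end{proof}

\end{document}
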